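# Local limits of logarithmic, Coulomb and Riesz gases are automatically quasi-Gibbs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Osada proved that a limit of finite log-gases is quasi-Gibbs if the correlation functions converge and the force exerted by distant particles, suitably compensated, is tight. We show that this tightness is automatic. For a class of interactions containing all Riesz and logarithmic kernels in all dimensions, an infinite limit is quasi-Gibbs if and only if it is almost surely not contained in the zero set of a nonnegative polynomial of bounded degree. The external potentials may diverge at any rate. We also identify the exterior field. This gives exact Dobrushin–Lanford–Ruelle (DLR) equations for one-dimensional log-gases without any local law, and for the bulk limit points of Riesz gases with $\max(0,d-2)\le s<d$, including Coulomb gases in dimension $d\ge3$.

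## 1. Introduction

### 1.1 Previous results

The quasi-Gibbs property was introduced in [O1]. The main theorems of [O2] derive it for a limit of finite Gibbs measures from three kinds of hypotheses:

- bounds on, and convergence of, all correlation functions;
- convergence of the potentials, after a linear term is removed from the external potential;
- a uniform cancellation between that linear term and the force of distant particles, called (H.3), or (H.4) for logarithmic interactions.

The last hypothesis is the difficult one. It was verified for $\mathrm{Airy}_\beta$, $\beta=1,2,4$, in [OT]. The strongest later results known to me are the following.

- Conditional laws are known for a class of determinantal processes [B].
- DLR equations are known for $\mathrm{Sine}_\beta$ [DHLM], circular Riesz gases with $d-1<s<d$ [DV], periodic one-dimensional Riesz gases [P], and bulk limits of the two-dimensional Coulomb gas [L]. Leblé [L] asks for DLR equations for Riesz gases with $s\in[d-2,d)$, in particular Coulomb gases in $d\ge3$, and for a description of edge limits.
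- For Coulomb limits, Thoma [T1] proved that conditional laws are absolutely continuous, and noted that his estimate does not give the reverse absolute continuity. H. and S. Osada [OO] studied conditional densities and computed logarithmic derivatives in all $d\ge2$, under hypotheses that include convergence of the external forces.
- S. Osada [SO] computed the logarithmic derivative of $\mathrm{Airy}_\beta$ for all $\beta>0$, and showed that a logarithmic derivative yields conditional densities in $W^{1,1}_{\rm loc}$.

### 1.2 Setting

A configuration is a locally finite counting measure on $\mathbb R^d$. We use the vague topology, count points with multiplicity, and write $\gamma_\Lambda$ for the restriction of $\gamma$ to $\Lambda$. Balls are open, and $B_r=B(0,r)$. Fix an integer $k\ge1$. The following assumptions hold throughout.

**(K)** The pair potential $\Psi$ is even and continuous on $\mathbb R^d\setminus\{0\}$, bounded below near $0$, and smooth near infinity. Either $\Delta^k\Psi\ge0$ near infinity or $\Delta^k\Psi\le0$ near infinity. For all $\rho,\varepsilon>0$,
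$$|\Delta^k\Psi(y-x)-\Delta^k\Psi(y)|\le\varepsilon|\Delta^k\Psi(y)|\qquad\text{for }|x|\le\rho\text{ and }|y|\text{ large}.$$
We put $\Psi(0)=+\infty$.

Let $g_s(x)=|x|^{-s}/s$ for $s\neq0$, and $g_0(x)=-\log|x|$. Since $\Delta^kg_s$ is a multiple of $|x|^{-s-2k}$, (K) holds for $\Psi=\beta g_s$ for all $\beta>0$, $s\in\mathbb R$, $d$ and $k$.

**(F)** The external potentials are $\Phi_n=\varphi_n+h_n$, where $\varphi_n:\mathbb R^d\to(-\infty,\infty]$ converges a.e. to some $\Phi$, $h_n\in C^{2k}(\mathbb R^d)$, and for every $\rho$,
$$\sup_n\Big(\sup_{B_\rho}\varphi_n^-+\|\varphi_n\|_{L^1(B_\rho)}+\sup_{B_\rho}|\Delta^kh_n|\Big)<\infty .$$

For example, the $h_n$ may be completely arbitrary polynomials of degree less than $2k$.

**(G)** The random configurations $\gamma_n$ are a.s. finite and converge in law to a random configuration $\gamma$. There are $R_n\to\infty$ such that $\gamma_n$ is canonical Gibbs in $\Lambda=B_{R_n}$. That is, given $(\gamma_n)_{\Lambda^c}=\xi$ and $\gamma_n(\Lambda)=m$, the points in $\Lambda$, in random order, have density proportional to
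$$\exp\Big(-\sum_i\Phi_n(x_i)-\sum_{i<j}\Psi(x_i-x_j)-\sum_i\sum_{y\in\xi}\Psi(x_i-y)\Big).$$
The same then holds in every Borel subset of $B_{R_n}$.

Put $H(\mathbf x)=\sum_i\Phi(x_i)+\sum_{i<j}\Psi(x_i-x_j)$. We call $\gamma$ **quasi-Gibbs** if, for all $r>0$, $m\ge1$ and almost every $\xi$, the points in $B_r$, given $\gamma_{B_r^c}=\xi$ and $\gamma(B_r)=m$, have a density between $c^{-1}e^{-H}$ and $ce^{-H}$, where $c=c(r,m,\xi)<\infty$. This implies Definition 2.1 of [O2], with no cut-off sets needed.

Let $\kappa=2k-2$ if $\Delta^k\Psi$ vanishes near infinity, and $\kappa=2k$ otherwise. A configuration is **degenerate** if some nonzero polynomial $p\ge0$ of degree at most $\kappa$ vanishes at all its points.

### 1.3 Results

**Theorem 1.** Assume (K), (F) and (G).

(a) If $\gamma$ is a.s. infinite, the following are equivalent:

- (i) $\gamma$ is quasi-Gibbs;
- (ii) for every $r$, the law of $\gamma_{B_r}$ is absolutely continuous with respect to the Poisson law;
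- (iii) $\gamma$ is a.s. nondegenerate.

(b) If $d=1$ and $\gamma$ is a.s. infinite, then $\gamma$ is quasi-Gibbs.

(c) If $k=1$ and $\Psi$ is harmonic near infinity, as in the Coulomb case, then $\gamma$ is quasi-Gibbs with no further assumption.

Thus (H.1), (H.4) and all the correlation estimates can be deleted from [O2, Theorem 2.2], keeping only convergence in law. We add just the local $L^1$ bound in (F) and, when $d=1$, that there are infinitely many particles. Theorem 2.1 of [O2] also allows arbitrary $n$-dependent pair potentials. In that generality (H.3) cannot be deleted, as Section 6 shows.

Next let $\Psi=\beta g_s$ with $0\le s<d$, and let $\xi$ be a configuration of polynomial growth. Call $U\in L^1_{\rm loc}$ a **potential of $\xi$** if
$$\partial^\alpha U=\sum_{y\in\xi}\partial^\alpha\Psi(\cdot-y)$$
as distributions for all sufficiently large $|\alpha|$. Potentials are smooth off $\xi$, and any two differ by a polynomial. The next theorem determines which one governs the conditional law.

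**Theorem 2.** Let $\Psi=\beta g_s$ with $\beta>0$ and $0\le s<d$. Assume (F) with $\varphi_n=0$, assume (G), and assume that $\Delta^k\Phi_n$ converges locally uniformly to a constant. Suppose that one of the following holds.

**(A)** There are $\theta\in(0,1)$ and a nonempty open cone $\Gamma$ such that, almost surely, $\gamma(B(z,1))=O(|z|^\theta)$ as $z\to\infty$, and for every $\varepsilon>0$, $\operatorname{dist}(z,\gamma)=O(|z|^\varepsilon)$ as $z\to\infty$ in $\Gamma$.

**(B)** $d=1$, $s=0$, and $\gamma$ is a.s. infinite.

Let $\Lambda$ be a bounded Borel set. Then almost surely $\gamma_{\Lambda^c}$ has a potential $U$, unique up to a constant, such that

- in case (A), $\int_K|U(Rz)|\,dz=o(R)$ as $R\to\infty$, for each compact $K\subset\Gamma$;
- in case (B), $\lim_{z\to y}\big(U(z)-\Psi(z-y)\big)=O(\log|y|)$ as $|y|\to\infty$ in $\gamma_{\Lambda^c}$.

Given $\gamma_{\Lambda^c}$ and $\gamma(\Lambda)=m$, the points in $\Lambda$ have density proportional to
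$$\exp\Big(-\sum_{i<j}\Psi(x_i-x_j)-\sum_iU(x_i)\Big).\tag{1}$$

If (A) holds with $\Gamma=\mathbb R^d$, then $U$ is obtained by truncating the interaction. Let $\zeta\in C_c^\infty(B_1)$ be even, nonnegative and equal to $1$ near $0$, and put $\Psi^R(x)=R^{-s}(\zeta\Psi)(x/R)$. Then, for $x,x'\notin\gamma_{\Lambda^c}$,
$$U(x)-U(x')=\lim_{R\to\infty}\sum_{y\in\gamma_{\Lambda^c}}\big[\Psi^R(x-y)-\Psi^R(x'-y)\big].\tag{2}$$

For applications, let $Q\in C^2(\mathbb R^d)$ be confining, and let $(X_1,\dots,X_n)$ have density proportional to
$$\exp\Big(-\beta n^{-s/d}\Big[\sum_{i<j}g_s(X_i-X_j)+n\sum_iQ(X_i)\Big]\Big).$$
A *limit point at $x_0$* is a subsequential limit in law of $\gamma_n=\sum_i\delta_{n^{1/d}(X_i-x_0)}$.

**Corollary 3.** Let $\beta>0$.

1. $\mathrm{Airy}_\beta$ is quasi-Gibbs and satisfies the DLR equations (1).
2. If $d\ge2$ and $s=d-2$, every limit point at any $x_0$, including edge points, is quasi-Gibbs.
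3. Let $\max(0,d-2)\le s<d$. Let $Q$ and the bulk point $x_0$ satisfy the hypotheses of the local laws of [AS] if $s=d-2$, or of [PS] if $s>d-2$. Then every limit point at $x_0$ satisfies the DLR equations (1)–(2).

Part 3 answers Leblé's question on Riesz gases for $s\ge0$. The DLR equations in part 1 are an integrated counterpart of the formula in [SO]. What is new there is that the same proof covers every limit in case (B), with no estimate specific to the model. We do not treat hard walls at finite distance, and we do not verify (A) at the edge in dimension $d\ge2$.

**Method.** A typical particle cannot lower its energy much by moving. So if the far field were huge, every particle would lie near a global minimum of the normalized field. By Liouville's theorem the normalized limit field is a polynomial, which forces degeneracy.

Combining one-particle moves with mean value properties is in the spirit of [T1, T2]. Blow-up followed by a Liouville theorem is a standard device in elliptic regularity. Taylor expansion of the far field is used in [O1, O2, OO].

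## 2. Polyharmonic functions

The following consequences of classical facts are all the analysis we need.

**Lemma 4.** (a) Let $1\le r<a<b$ and $K=\{a\le|z|\le b\}$. There is $C$ such that, for all $u\in C^{2k}(\mathbb R^d)$,
$$\|u\|_{C^1(B_r)}\le C\big(\|u\|_{L^1(B_1)}+\|\Delta^ku\|_{L^\infty(B_{b+1})}+\|u^-\|_{L^1(K)}\big).$$

(b) If $\Delta^kf=0$ on $\mathbb R^d$ and $\int_{B_t}f^-=O(t^{d+\lambda})$ as $t\to\infty$, then $f$ is a polynomial of degree at most $\max(\lambda,2k-2)$.

*Proof.* Let $F$ be the standard fundamental solution of $\Delta^k$. It is smooth off $0$, and $F,\nabla F\in L^1_{\rm loc}$.

Suppose $\Delta^kf=0$ in $B_{b+1}$. Take $\tau\in C_c^\infty(B_b)$ equal to $1$ on $B_a$. For $x\in B_r$,
$$\Delta_z^k\big(\tau(z)F(z-x)\big)=\delta_x+L(x,z),$$
where $L$ is smooth and supported in $z\in K$. Pairing with $f$ gives $f(x)=-\int_KL(x,z)f(z)\,dz$. Hence
$$\sup_{B_r}|\partial^\alpha f|\le C_\alpha\|f\|_{L^1(K)}.\tag{3}$$

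By Pizzetti's formula, the mean of $f$ over $\partial B_t$ is a polynomial in $t$ of degree at most $2k-2$. By equivalence of norms on such polynomials, its coefficients are bounded by $C\|f\|_{L^1(B_1)}$. Since $|f|=f+2f^-$,
$$\|f\|_{L^1(K)}\le C\|f\|_{L^1(B_1)}+2\|f^-\|_{L^1(K)}.\tag{4}$$

For (a), put $v=F*(1_{B_{b+1}}\Delta^ku)$. Then $\|v\|_{C^1(B_{b+1})}\le C\|\Delta^ku\|_{L^\infty(B_{b+1})}$. Apply (3) and (4) to $f=u-v$.

For (b), let $\lambda'=\max(\lambda,2k-2)$. Pizzetti's formula gives $\int_{B_t}|f|=O(t^{d+\lambda'})$. Rescaling (3) gives $\sup_{B_t}|\partial^\alpha f|=O(t^{\lambda'-|\alpha|})$. So all derivatives of order greater than $\lambda'$ vanish. ∎

## 3. The far field is automatically tight

Using an even cutoff, write $\Psi=\Psi_0+\Psi_1$, where $\Psi_0$ has bounded support and is bounded below, and $\Psi_1\in C^\infty(\mathbb R^d)$. Put $q=\Delta^k\Psi_1$. For a finite configuration $\eta$ and $x\in\eta$, define
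$$V_{n,\eta}=h_n+\sum_{y\in\eta}\Psi_1(\cdot-y),\qquad W^x=\Phi_n+\sum_{y\in\eta-\delta_x}\Psi(\cdot-y),$$
$$A_{n,\rho}(\eta)=\sum_{x\in\eta\cap B_\rho}\int_{B_\rho}e^{W^x(x)-W^x(z)}\,dz.$$
A term with $W^x(x)=\infty$ is read as $+\infty$.

Let $\rho\le R_n$. Given all the other particles, a particle $x$ of $\gamma_n$ in $B_\rho$ has an a.e. positive density $f\propto e^{-W^x}$ on $B_\rho$. Its term in $A_{n,\rho}$ is $1/f(x)$, which has mean $|B_\rho|$. Therefore
$$\mathbb E\big[A_{n,\rho}(\gamma_n)\,\big|\,\gamma_n(B_\rho)\big]=|B_\rho|\,\gamma_n(B_\rho).\tag{5}$$
This identity replaces all model-specific estimates.

**Lemma 5.** Let $\eta_j$ be a vaguely convergent sequence of finite configurations. Let $u_j=V_{n_j,\eta_j}+c_j$, with arbitrary indices $n_j$ and constants $c_j$. Put $M_j=\sum_{y\in\eta_j}q(y)$. Then, for all $\rho,\varepsilon>0$ and with constants independent of $j$,
$$\sup_{B_\rho}|\Delta^ku_j-M_j|\le\varepsilon|M_j|+C_{\rho,\varepsilon},\qquad\sum_{y\in\eta_j}|q(y)|\le C\big(1+\|u_j\|_{L^1(B_1)}\big).$$

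*Proof.* The number of points of $\eta_j$ in any fixed ball is bounded. Since $q$ has one sign near infinity, $\sum_{y\in\eta_j}|q(y)|\le|M_j|+C$. Also
$$\Delta^ku_j(x)-M_j=\Delta^kh_{n_j}(x)+\sum_{y\in\eta_j}\big(q(y-x)-q(y)\big).$$
The first term is bounded by (F). By (K), the points outside a large ball contribute at most $\varepsilon\sum|q(y)|$. The remaining points contribute a bounded amount. This proves the first estimate.

Now take $\rho=1$ and $\varepsilon=1/2$, and integrate against a probability density $\psi\in C_c^\infty(B_1)$. This gives $|M_j|\le2|\int u_j\Delta^k\psi|+C$, and the second estimate follows. ∎

Write $\operatorname{Lip}_rv$ for the Lipschitz constant of $v$ on $B_r$. The key estimate is deterministic.

**Proposition 6.** Let $\eta$ be nondegenerate and $r\ge1$. There are an open neighbourhood $\mathcal U$ of $\eta$ and constants $\rho,C$ such that
$$\operatorname{Lip}_rV_{n,\eta'}\le C\log\big(e+A_{n,\rho}(\eta')\big)$$
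for all $n$ and all finite $\eta'\in\mathcal U$.

*Proof.* Suppose not. Then there are finite $\eta_j\to\eta$ and indices $n_j$ such that $V_j=V_{n_j,\eta_j}$ satisfies
$$\operatorname{Lip}_rV_j>j\,b_j,\qquad b_j:=\log\big(e+A_{n_j,j}(\eta_j)\big)\in[1,\infty).\tag{6}$$

*Step 1: particles are approximate minima.* Let $x\in\eta$, and choose $x_j\in\eta_j$ with $x_j\to x$. Let $K$ be a compact set of positive measure containing no point of $\eta$. We have $W^{x_j}=V_j+e_j$, where
$$e_j=\varphi_{n_j}-\Psi_1(\cdot-x_j)+\sum_{y\in\eta_j-\delta_{x_j}}\Psi_0(\cdot-y).$$
For large $j$, the points of $\eta_j$ stay a fixed distance from $K$. Hence (F) and (K) give $e_j(x_j)\ge-C$ and $\|e_j\|_{L^1(K)}\le C$.

For large $j$ we also have $K\cup\{x_j\}\subset B_j$. By Jensen's inequality,
$$\frac1{|K|}\int_K\big(W^{x_j}(x_j)-W^{x_j}(z)\big)^+dz\le\log\Big(1+\frac{A_{n_j,j}(\eta_j)}{|K|}\Big).$$
Consequently, for large $j$,
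$$\int_K\big(V_j(x_j)-V_j(z)\big)^+dz\le C_{x,K}\,b_j.\tag{7}$$

*Step 2: compactness.* The empty configuration is degenerate, so we can fix $x^0\in\eta$ and $x^0_j\in\eta_j$ with $x_j^0\to x^0$. Put
$$u_j=V_j-V_j(x_j^0),\qquad a_j=\|u_j\|_{L^1(B_1)}.$$
By Lemma 5, $M_j=O(1+a_j)$, and $\Delta^ku_j=O(1+a_j)$ on each ball.

For any $\rho\ge1$ there is a shell $K=\{a\le|z|\le b\}$ with $\rho<a<b$ that contains no point of $\eta$. By (7), $\|u_j^-\|_{L^1(K)}\le Cb_j$. Lemma 4(a) now gives
$$\|u_j\|_{C^1(B_\rho)}\le C_\rho(a_j+b_j)\qquad\text{for large }j.$$

Taking $\rho=r$ and using (6), we get $a_j/b_j\to\infty$. Along a subsequence, therefore, $u_j/a_j$ converges locally uniformly on $\mathbb R^d$ to some $u$, and $M_j/a_j$ converges to some $M$. We have $\|u\|_{L^1(B_1)}=1$ and $u(x^0)=0$.

*Step 3: the limit is a polynomial.* By Lemma 5, $\Delta^ku=M$ as distributions. If $q$ vanishes near infinity, then $M_j$ is bounded, so $M=0$.

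Dividing (7) by $a_j$ shows that $u(x)\le u(z)$ for all $x\in\eta$ and $z\notin\eta$. By continuity this holds for all $z$. Thus $u\ge0$, and $u$ vanishes on $\eta$.

Apply Lemma 4(b) with $\lambda=0$, with $k+1$ in place of $k$ if $M\ne0$. It shows that $u$ is a polynomial of degree at most $\kappa$. Since $u\neq0$, the configuration $\eta$ is degenerate, a contradiction. ∎

Let $\mathcal C$ be the space of continuous functions on $\mathbb R^d$ modulo constants. It is Polish under locally uniform convergence of the representatives vanishing at $0$. Put $V_n=V_{n,\gamma_n}\in\mathcal C$.

**Proposition 7.** Suppose $\gamma$ is a.s. nondegenerate. Along a subsequence, $(\gamma_n,V_n)$ converges in law to a pair $(\gamma,V)$ with the following properties.

(a) For each $r\ge1$ there are open sets $O_1\subset O_2\subset\cdots$ covering all nondegenerate configurations, and constants $c_J>0$, such that
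$$\mathbb E\big[1_{O_J}(\gamma)\,e^{c_J\operatorname{Lip}_rV}\big]<\infty\qquad\text{for all }J.$$

(b) For a bounded Borel set $\Lambda$, put
$$V^\Lambda=V-\sum_{y\in\gamma_\Lambda}\Psi_1(\cdot-y)\in\mathcal C,\qquad U^\Lambda=V^\Lambda+\sum_{y\in\gamma_{\Lambda^c}}\Psi_0(\cdot-y).$$
Given $\mathcal G_\Lambda=\sigma(\gamma_{\Lambda^c},\gamma(\Lambda),V^\Lambda)$, the points in $\Lambda$ have density proportional to $\exp\big(-H(\mathbf x)-\sum_iU^\Lambda(x_i)\big)$.

*Proof.* Shrink each neighbourhood $\mathcal U$ of Proposition 6 so that $\eta'(B_\rho)$ is bounded on it, say by $m_0$. By (5), for large $n$,
$$\mathbb E\big[1_{\mathcal U}(\gamma_n)\,e^{\operatorname{Lip}_rV_n/C}\big]\le e+m_0|B_\rho|.$$
By the Lindelöf property, countably many such neighbourhoods cover the nondegenerate configurations. Let $O_J$ be the union of the first $J$. For some $c_J>0$,
$$C_J:=\limsup_n\mathbb E\big[1_{O_J}(\gamma_n)\,e^{c_J\operatorname{Lip}_rV_n}\big]<\infty.\tag{8}$$
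By the portmanteau theorem,
$$\limsup_n\mathbb P(\operatorname{Lip}_rV_n>t)\le\mathbb P(\gamma\notin O_J)+C_Je^{-c_Jt}.$$
Let $t\to\infty$ and then $J\to\infty$. The Arzelà–Ascoli theorem shows that $(V_n)$ is tight in $\mathcal C$. Pass to a subsequence along which $(\gamma_n,V_n)$ converges. The integrand in (8) is lower semicontinuous, so (a) follows.

For (b), use Skorokhod's representation to assume a.s. convergence. First let $\Lambda=B_r$, with $r$ such that $\gamma(\partial B_r)=0$ a.s. This excludes only countably many $r$. Then the interior configurations, the exterior configurations and the numbers of interior points converge. So do the fields
$$V_n^\Lambda=h_n+\sum_{y\in(\gamma_n)_{\Lambda^c}}\Psi_1(\cdot-y),$$
and $V_n^\Lambda$ is a function of the exterior configuration.

By (G), the conditional density of the interior points of $\gamma_n$ is proportional to
$$\exp\Big(-\sum_i\Big[\varphi_n(x_i)+V_n^\Lambda(x_i)+\sum_{y\in(\gamma_n)_{\Lambda^c}}\Psi_0(x_i-y)\Big]-\sum_{i<j}\Psi(x_i-x_j)\Big),$$
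where we normalize $V_n^\Lambda(0)=0$. For almost every realization, these functions are bounded uniformly in large $n$, and converge a.e. to $\exp(-H-\sum_iU^\Lambda(x_i))$. The limit is positive a.e., since $\Phi\in L^1_{\rm loc}$ by Fatou's lemma.

Hence the conditional laws converge in total variation. Testing against bounded continuous functions of the interior configuration and of $((\gamma_n)_{\Lambda^c},\gamma_n(\Lambda),V_n^\Lambda)$ proves (b) for this ball.

For a Borel set $\Lambda\subset B_r$ we have $\mathcal G_\Lambda=\sigma(\mathcal G_{B_r},\gamma_{B_r\setminus\Lambda})$. So (b) follows by conditioning the density in $B_r$ on the points in $B_r\setminus\Lambda$. ∎

## 4. Proof of Theorem 1

Clearly (i) implies (ii).

**(ii) implies (iii).** Let $p_1,\dots,p_N$ be a basis of the polynomials of degree at most $\kappa$. The polynomial $\det(p_i(x_j))$ on $(\mathbb R^d)^N$ is not identically zero, so its zero set is Lebesgue null. Under (ii), almost surely no $N$ points of $\gamma$ lie in the zero set of a nonzero polynomial of degree at most $\kappa$. If $\gamma$ is infinite, we obtain more than (iii):
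$$\text{almost surely, }\gamma_{B_r^c}\text{ is nondegenerate for every }r.\tag{9}$$

**(iii) implies (i).** Proposition 7(b) gives (ii), and hence (9).

Fix $\Lambda=B_r$ and $m\ge1$. Condition on $\gamma_{\Lambda^c}=\xi$ and $\gamma(\Lambda)=m$, and let $\pi$ be the conditional law of $V^\Lambda$. Put
$$H_\xi(\mathbf x)=H(\mathbf x)+\sum_i\sum_{y\in\xi}\Psi_0(x_i-y).$$
Almost surely $\xi$ has no point on $\partial\Lambda$, so the added term is bounded on $\Lambda^m$. By Proposition 7(b), the conditional density is
$$e^{-H_\xi(\mathbf x)}\int\frac{e^{-\sum_iv(x_i)}}{Z(v)}\,\pi(dv),\qquad Z(v)=\int_{\Lambda^m}e^{-H_\xi(\mathbf x)-\sum_iv(x_i)}\,d\mathbf x.\tag{10}$$
We must bound the $\pi$-integral above and below, uniformly in $\mathbf x$.

The set $\{\xi+\sum_{i=1}^m\delta_{x_i}:x_i\in\overline\Lambda\}$ is compact. By (9) it consists of nondegenerate configurations. So it lies in one of the sets $O_J$ of Proposition 7(a), taken for the radius $\max(r,1)$.

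For almost every $\xi$, the conditional versions of the expectations in Proposition 7(a) are finite for all $J$ simultaneously. Since $\operatorname{Lip}_rV^\Lambda\le\operatorname{Lip}_rV+Cm$, there is $c=c(r,m,\xi)>0$ with
$$\int e^{c\operatorname{Lip}_rv}\,\pi(dv)<\infty.\tag{11}$$

Let $\delta=c/m$ and
$$Z_\delta=\min_{z\in\overline\Lambda}\int_{(\Lambda\cap B(z,\delta))^m}e^{-H_\xi}.$$
This is the minimum of a positive continuous function on a compact set, so $Z_\delta>0$. Restrict the integral defining $Z(v)$ to the $\delta$-neighbourhood of a minimum point of $v$ on $\overline\Lambda$. This gives the upper bound in
$$\frac{e^{-2rm\operatorname{Lip}_rv}}{Z(0)}\le\frac{e^{-\sum_iv(x_i)}}{Z(v)}\le\frac{e^{c\operatorname{Lip}_rv}}{Z_\delta}.$$
The lower bound holds because $v$ oscillates by at most $2r\operatorname{Lip}_rv$ on $\Lambda$. Integrating against $\pi$ and using (10) and (11) proves (i). This completes part (a).

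**Part (b).** An infinite configuration has infinitely many distinct points. A nonzero polynomial in one variable has finitely many zeros. So (iii) holds.

**Part (c).** Here $\kappa=0$, so nondegenerate means nonempty. The quasi-Gibbs property concerns only $m\ge1$. We may therefore assume $\mathbb P(\gamma\ne\emptyset)>0$ and condition on this event, provided (G) is preserved.

By a diagonal argument there are $R_n'\le R_n$ with $R_n'\to\infty$ such that $(\gamma_n,1\{\gamma_n(B_{R_n'})\ge1\})$ converges in law to $(\gamma,1\{\gamma\ne\emptyset\})$. Conditioned on $\gamma_n(B_{R_n'})\ge1$, the process $\gamma_n$ is still canonical Gibbs in $B_{R_n'}$. So (G) holds for the conditioned processes, and their limit is a.s. nondegenerate.

The proof that (iii) implies (i) used infiniteness only through (9), to show that $\xi+\sum_{i=1}^m\delta_{x_i}$ is nondegenerate. Here this is automatic because $m\ge1$. ∎

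## 5. Proof of Theorem 2

Take $\Psi_0=\zeta\Psi$, with $\zeta$ as in the statement. Then $\Psi_0$ is nonnegative, integrable and supported in $B_1$. Also $\Psi_1(0)=0$, and $|\partial^\alpha\Psi_1(x)|\le C_\alpha(1+|x|)^{-|\alpha|}$ for $|\alpha|\ge1$.

In case (B), $\gamma$ is nondegenerate. In case (A), for each $z\in\Gamma$ there are $x_t\in\gamma$ with $x_t/t\to z$ as $t\to\infty$. If a nonzero polynomial vanished on $\gamma$, its top homogeneous part would vanish on $\Gamma$, which is impossible. So Proposition 7 applies in both cases.

Assume $(\gamma_n,V_n)\to(\gamma,V)$ almost surely, fix $V(0)=0$, and put
$$W=V+\sum_{y\in\gamma}\Psi_0(\cdot-y).$$
Modulo constants,
$$U^\Lambda=W-\sum_{y\in\gamma_\Lambda}\Psi(\cdot-y).\tag{12}$$
All statements below hold almost surely, and constants may depend on the realization.

### Step 1. An equation for $V$

By Lemma 5, $\sup_n\sum_{y\in\gamma_n}|q(y)|<\infty$. In case (B), $q$ is a nonzero multiple of $|y|^{-2k}$ near infinity, so Fatou's lemma gives $\sum_{y\in\gamma}(1+|y|)^{-2k}<\infty$. Thus in both cases
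$$\gamma(B(z,1))\le C(1+|z|)^\theta,\tag{13}$$
where we set $\theta=2k$ in case (B).

Fix an integer $\ell>d+\theta$. For $|\alpha|\ge\ell$, (13) gives
$$\sum_{y\in\gamma}|\partial^\alpha\Psi_1(x-y)|\le C_\alpha(1+|x|)^\theta.\tag{14}$$
Let $T_y$ be the Taylor polynomial of degree $\ell-1$ of $\Psi_1(\cdot-y)$ at $0$. Then
$$G=\sum_{y\in\gamma}\big(\Psi_1(\cdot-y)-T_y\big)$$
is smooth, and it and all its derivatives grow at most polynomially.

Choose $k'>k$ with $2k'\ge\ell$. For bounded $x$ and large $|y|$,
$$|\Delta^{k'}\Psi_1(x-y)|\le C|y|^{-2}|q(y)|.$$
Both sides are zero if $q$ vanishes near infinity. So the tails of $\sum_{y\in\gamma_n}\Delta^{k'}\Psi_1(x-y)$ are small, uniformly in $n$ and locally uniformly in $x$. Also $\Delta^{k'}h_n\to0$ as distributions. Passing to the limit gives
$$\Delta^{k'}(V-G)=0.\tag{15}$$

### Step 2. One-sided bounds

For $x\in\gamma$, let $W^x=W-\Psi(\cdot-x)$, extended continuously at $x$. Put
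$$w(x)=W^x(x)=V(x)+\sum_{y\in\gamma-\delta_x}\Psi_0(x-y)\ge V(x).$$
By Proposition 7(b), the proof of (5) applies to
$$A_R=\sum_{x\in\gamma\cap B_R}\int_{B_R}e^{w(x)-W^x(z)}\,dz.$$
Hence $\mathbb P(A_R>R^{d+1}\gamma(B_R))=O(1/R)$. Apply the Borel–Cantelli lemma along $R=2^j$. With (13) and monotonicity in $R$, this gives $A_R\le R^C$ for large $R$.

Since $\Psi(z-x)\ge-\beta\log(2R)$ for $x,z\in B_R$ and $R\ge1$, we get
$$e^{w(x)}\int_{B_R}e^{-W}\le R^C\qquad(x\in\gamma\cap B_R,\ R\text{ large}).$$
We use this twice: once with a fixed particle $x$, and once with the integral restricted to $B_1$. The results are
$$\int_{B_R}e^{-W}\le R^C\quad(R\text{ large}),\qquad V(x)\le w(x)\le C\log(2+|x|)\quad(x\in\gamma).\tag{16}$$

By Jensen's inequality, $\int_{B(z,1)}W^-\le C\log(2+|z|)$. By (13), $\int_{B(z,1)}(W-V)\le C(1+|z|)^\theta$. Therefore
$$\int_{B(z,1)}V^-\le C(1+|z|)^\theta.\tag{17}$$

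Now (15), (17) and Lemma 4(b) show that $V-G$ is a polynomial. Thus $W$ is a potential of $\gamma$, and $U^\Lambda$ is a potential of $\gamma_{\Lambda^c}$. By (14), there is $N\ge\ell$ such that
$$\partial^\alpha V(x)=\sum_{y\in\gamma}\partial^\alpha\Psi_1(x-y)=O\big((1+|x|)^\theta\big)\qquad(|\alpha|\ge N).\tag{18}$$

### Step 3A. Growth in case (A)

Choose $\varepsilon>0$ with $\theta':=\theta+N\varepsilon<1$. Let $\Gamma'$ be a closed cone with $\Gamma'\setminus\{0\}\subset\Gamma$. For large $z\in\Gamma'$, put $\rho=|z|^\varepsilon$ and $B=B(z,\rho)\subset\Gamma$. Let $P$ be the Taylor polynomial of $V$ at $z$ of degree $N-1$. By (18), $|V-P|\le C|z|^{\theta'}$ on $B$.

By (A), used with exponent $\varepsilon/2$, every point of $B$ is within distance $o(\rho)$ of a particle in $B$. At that particle $V\le C\log|z|$, by (16). By (17), every point of $B$ is also within distance $o(\rho)$ of a point of $B$ where $V\ge-C|z|^\theta$.

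Equivalence of norms on polynomials gives $\sup_B|\nabla P|\le C_N\rho^{-1}\sup_B|P|$. Combining these facts,
$$\sup_B|P|\le C|z|^{\theta'}+o(1)\sup_B|P|.$$
Hence
$$V(z)=O(|z|^{\theta'})\qquad\text{as }z\to\infty\text{ in }\Gamma'.\tag{19}$$
Together with (12) and (13), this gives $\int_K|U^\Lambda(Rz)|\,dz=O(R^{\theta'})=o(R)$ for every compact $K\subset\Gamma$.

### Step 3B. Growth in case (B)

We need a lower bound on $w$. Let $x\in\gamma$, with $R=|x|+3$ large. Put
$$P(z)=\prod_{y\in\gamma,\ |y-x|\le2}(z-y).$$
Its degree $D$ is at most $R^C$. On $[x-1,x+1]$ we have $W=-\beta\log|P|+S$, where $S=V-\sum_{|y-x|\le2}\Psi_1(\cdot-y)$. Since $V-G$ is a polynomial, $|S'|\le R^C$ there. Also $e^{-w(x)}=|P'(x)|^\beta e^{-S(x)}$.

Choose $\delta=R^{-C}$ so that $|S-S(x)|\le1$ on $I=[x-\delta,x+\delta]$. Markov's polynomial inequality states that
$$\max_I|P'|\le D^2\delta^{-1}\max_I|P|.$$
It implies that $\max_I|P|\ge\delta D^{-2}|P'(x)|$. It also implies that $|P|\ge\frac12\max_I|P|$ on a subinterval of length $\delta/(2D^2)$. Hence
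$$\int_Ie^{-W}\ge R^{-C}e^{-w(x)}.$$
By (16), $w(x)=O(\log|x|)$. By (12), $U^\Lambda$ has the stated growth property.

### Step 4. The field is determined by the exterior

Two potentials of $\gamma_{\Lambda^c}$ with the stated growth property differ by a polynomial $p$. In case (A), $\int_K|p(Rz)|\,dz=o(R)$ for a closed ball $K\subset\Gamma$. In case (B), $p(y)=O(\log|y|)$ on an unbounded subset of $\mathbb R$. In both cases $p$ is constant. This proves uniqueness.

The properties characterizing $U^\Lambda$ are Borel conditions on $(\gamma_{\Lambda^c},V^\Lambda)$, and they hold almost surely. By uniqueness, the conditional law of $V^\Lambda$ given $\gamma_{\Lambda^c}$ is a point mass. Thus $\mathcal G_\Lambda=\sigma(\gamma_{\Lambda^c},\gamma(\Lambda))$ up to null sets, and Proposition 7(b) becomes (1).

### Step 5. The truncation formula

Let $\Gamma=\mathbb R^d$. By (13) and (19),
$$\int_{B(z,1)}|W|\le C(1+|z|)^{\theta'}.\tag{20}$$
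Put $S_R=W-\sum_{y\in\gamma}\Psi^R(\cdot-y)$, a smooth function. On any fixed ball, $\Psi-\Psi^R$ is constant for large $R$. By (12), it therefore suffices to show that $\nabla S_R\to0$ locally uniformly.

Away from the origin, the Fourier transform of $\Psi$ is $c^{-1}|\omega|^{s-d}$ for some $c\ne0$. Define $\chi$ by
$$\widehat\chi(\omega)=1-c|\omega|^{d-s}\widehat\Psi_0(\omega).$$
For $\omega\ne0$ this equals $c|\omega|^{d-s}\widehat\Psi_1(\omega)$. It decays rapidly, because all high derivatives of $\Psi_1$ are integrable. So $\chi$ is smooth.

The inverse transform of $|\omega|^{d-s}$ is smooth off $0$ and homogeneous of degree $s-2d$, and $\Psi_0$ has compact support. Hence
$$|\partial^\alpha\chi(x)|\le C_\alpha(1+|x|)^{s-2d-|\alpha|}.$$
In particular $\chi\in L^1$, and $\chi_R=R^{-d}\chi(\cdot/R)$ satisfies $|\nabla\chi_R(x)|\le C(R+|x|)^{-d-1}$. By (20), the convolution $W*\nabla\chi_R$ converges absolutely and is $O(R^{\theta'-1})$ on bounded sets. It remains to prove that
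$$\nabla S_R=W*\nabla\chi_R.\tag{21}$$

Fix $R$. Let $\alpha=\alpha'+\alpha''$, with $|\alpha'|\ge N$ and $|\alpha''|=1$. Up to a constant, $\Psi-\Psi^R=R^{-s}\Psi_1(\cdot/R)$. Comparing Fourier transforms of integrable functions gives
$$\partial^\alpha(\Psi-\Psi^R)=\Psi_0*\partial^\alpha\chi_R+\partial^{\alpha'}\Psi_1*\partial^{\alpha''}\chi_R.$$
Translate by $y$ and sum over $y\in\gamma$. Fubini's theorem applies by (13) and (14), since $\theta<1$. Using (18), we obtain
$$\partial^\alpha S_R=(W-V)*\partial^\alpha\chi_R+\partial^{\alpha'}V*\partial^{\alpha''}\chi_R=W*\partial^\alpha\chi_R.$$
The last equality is an integration by parts. It is justified by cutting off $\partial^{\alpha''}\chi_R$ at infinity and using (18), (19) and dominated convergence. Thus the difference $p$ of the two sides of (21) is a vector-valued polynomial.

Let $\psi\in C_c^\infty(B_1)$ and $\psi_T=T^{-d}\psi(\cdot/T)$. Then
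$$|\nabla\chi_R*\psi_T(z)|\le C(T+|z|)^{-d-1}.$$
For $|z|\le2T$ this follows by putting the derivative on $\psi_T$. For $|z|>2T$ it follows from the bound on $\nabla\chi_R$.

By this bound, (13) and (20), each side of (21) has integral $O(T^{\theta'-1})$ against $\psi_T$ as $T\to\infty$. So $\int p(Tz)\psi(z)\,dz\to0$ for every such $\psi$, which forces $p=0$. This proves (21), and hence (2). ∎

## 6. Applications and a counterexample

### Proof of Corollary 3

**Part 1.** At the soft edge of the Gaussian $\beta$-ensemble, $\Psi=\beta g_0$ and
$$\Phi_n(x)=\tfrac\beta4\big(2\sqrt n+n^{-1/6}x\big)^2,\qquad\Phi_n''=\tfrac\beta2n^{-1/3}\to0.$$
By [RRV, Theorem 1.1], any fixed number of the largest rescaled points converge jointly in law to the negatives of the lowest eigenvalues of the stochastic Airy operator. These eigenvalues form an infinite sequence tending to $+\infty$. So $\gamma_n$ converges in law to the infinite configuration $\mathrm{Airy}_\beta$. Apply Theorem 1(b) and Theorem 2(B) with $k=1$ and $h_n=\Phi_n$.

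**Part 2.** After rescaling, $\Psi=\beta g_s$ and $\Phi_n(x)=\beta n^{1-s/d}Q(x_0+n^{-1/d}x)$. Thus
$$\Delta\Phi_n(x)=\beta n^{(d-2-s)/d}\,\Delta Q(x_0+n^{-1/d}x).$$
For $s\ge d-2$ this converges locally uniformly to a constant. When $s=d-2$, apply Theorem 1(c) with $h_n=\Phi_n$.

**Part 3.** We use the following consequence of the point-number and discrepancy bounds in [AS, Theorem 1] and in [PS, Theorem 1 and its discrepancy corollary]. There are $C,c>0$ such that, for every $z\in\mathbb R^d$ and $L\ge C$,
$$\limsup_n\mathbb P\big(\gamma_n(B(z,L))\notin[1,CL^d]\big)\le Ce^{-cL}.$$
The events $\{\gamma(B(z,L))>CL^d\}$ and $\{\gamma(\overline{B(z,L)})=0\}$ are open. So each has probability at most $Ce^{-cL}$.

Apply the Borel–Cantelli lemma over $z\in\mathbb Z^d$, with $L=|z|^\varepsilon$ and rational $\varepsilon>0$. This gives (A) with $\Gamma=\mathbb R^d$ and any $\theta\in(0,1)$. The hypothesis on $\Phi_n$ was checked in part 2, so Theorem 2 applies. ∎

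### Why some condition such as (K) is needed

Place $2n$ particles in $[-n,n]$, with external potential $0$ there and $+\infty$ outside. Let the pair potential be
$$\Psi^n(x,y)=u(x)v(y/n)+u(y)v(x/n).$$
Here $u,v\ge0$ are smooth, $u$ is positive exactly on $(0,1)$, and $v$ is positive exactly on $(1/2,1)$. Then $\Psi^n\to0$ locally in $C^1$.

For $n\ge2$, the Gibbs weight relative to independent uniform points is $\exp\big(-\sum_iu(x_i)\sum_jv(x_j/n)\big)$. The second sum tends to infinity in probability. So the weight differs from the indicator that $(0,1)$ is empty by a term tending to $0$ in probability, and its mean tends to $e^{-1}$.

It follows that the correlation functions are uniformly bounded and converge a.e. to those of the unit Poisson process on $\mathbb R\setminus(0,1)$. Thus (H.1) and (H.2) of [O2] hold with $\Phi=\Psi=0$. The limit is not quasi-Gibbs for these potentials, because it never has a point in $(0,1)$. So (H.3) cannot be deleted for arbitrary $n$-dependent pair potentials.
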